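\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Empty}[Theorem]{}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\calH}{\mathscr{H}}
\newcommand{\calL}{\mathscr{L}}
\newcommand{\calM}{\mathscr{M}}
\newcommand{\calP}{\mathscr{P}}
\newcommand{\calR}{\mathscr{R}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Mass minimizing $G$ chains in subspaces of $L_1$]{On the existence of mass minimizing rectifiable $G$ chains of arbitrary dimension in finite dimensional subspaces of $L_1$}
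\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hausdorff measure, rectifiable chains, Plateau problem, hypermetric spaces}
\subjclass[2020]{Primary 49Q15, 49Q20, 52A21; Secondary 52A40, 60H30}

\begin{abstract}
Th. De Pauw and I. Vasilyev solved the Plateau problem for the Hausdorff mass of rectifiable $G$ chains of dimension 2 or of codimension 1 in a finite dimensional normed space $X$. We remove the restriction on the dimension of the chains when $X$ is isometric to a subspace of $L_1$, for instance when $X=\ell_p^n$ with $1\leq p\leq 2$. In these spaces every linear subspace is the range of a random projector which does not increase Hausdorff measure on average. Consequently H. Busemann's convexity conjecture holds there in every dimension and codimension. The main step is an inequality between the volumes of two central sections of the cross-polytope, which we prove by means of a controlled diffusion.
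\end{abstract}

\maketitle
\tableofcontents

\section{Foreword}

Let $(X,\|\cdot\|)$ be a normed space of dimension $n$, let $1\leq m\leq n-1$, and let $G$ be a complete normed Abelian group. The Hausdorff mass $\calM_H(T)$ of an $m$ dimensional rectifiable $G$ chain $T$ is the integral of the norm of its multiplicity against the Hausdorff measure $\calH^m_{\|\cdot\|}$. A cycle $B\in\calR_{m-1}(X,G)$ gives rise to the Plateau problem
\begin{equation*}
(\calP)\begin{cases}
\text{minimize }\calM_H(T)\\
\text{subject to } T\in\calR^{\mathrm{loc}}_m(X,G)\text{ and }\partial T=B\,.
\end{cases}
\end{equation*}
For a large class of groups, including $\bZ$ and all finite groups, the compactness needed in the direct method is supplied by the work of {\sc B. White} \cite{WHI.a,WHI.b}. The difficulty lies in the lower semicontinuity of $\calM_H$. It is tied to a question of {\sc H. Busemann} and {\sc C.M. Petty} \cite[Problem 10]{BUS.PET}: does a region of an $m$ plane have least Hausdorff measure among the surfaces with the same boundary? Busemann's convexity conjecture asks, more strongly, that the integrand of $\calH^m_{\|\cdot\|}$ extend to a norm on $\bigwedge_mX$; see \cite{ALV.THO,BUR.IVA}.

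Convexity was proved by Busemann \cite{BUS.49} for $m=n-1$ and by {\sc D. Burago} and {\sc S. Ivanov} \cite{BUR.IVA} for $m=2$. Building on these results, {\sc Th. De Pauw} and {\sc I. Vasilyev} \cite[Theorem 8.1]{DEP.VAS} solved $(\calP)$ for the same two values of $m$. They reduced the problem to finding, for each $m$ dimensional subspace $W$, a \emph{density contractor}. This is a random linear map into $W$ which on average preserves $\calH^m_{\|\cdot\|}$ on $W$ and does not increase it on any other $m$ plane. Real codimension 2 in complex normed spaces was later treated by Vasilyev \cite{VAS}. None of these results reaches the range $3\leq m\leq n-3$, even in $\ell_1^n$.

Here we treat all $m$ when $X$ is \emph{hypermetric}, that is, isometric to a subspace of $L_1$. These are the spaces whose dual unit ball is a zonoid, and they include all finite dimensional subspaces of $L_p$ for $1\leq p\leq2$. For such $X$ and every $m$ we prove the following.
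\begin{enumerate}
\item[(1)] Each $m$ dimensional subspace has a density contractor made of projectors, \ref{contractor}.
\item[(2)] Busemann's convexity conjecture holds, \ref{convex}.
\item[(3)] For every $G$, the Hausdorff mass is lower semicontinuous and chains lying in an $m$ plane are minimizing, \ref{lsc}.
\item[(4)] Problem $(\calP)$ has a solution for the coefficient groups of \cite{DEP.VAS}, \ref{main}.
\item[(5)] After adding an arbitrarily small Euclidean norm to $\|\cdot\|$, the Hausdorff mass is elliptic in the sense of Almgren, \ref{elliptic}.
\end{enumerate}
For the Holmes--Thompson area of a hypermetric space, convexity follows from the Crofton formulas of {\sc R. Schneider} and {\sc J.A. Wieacker} \cite{SCH.WIE}. The Hausdorff measure does not in general obey such formulas \cite{SCH}, and the weights that we use depend on $W$.

The proof takes place in $\ell_1^N$. We project onto $W$ along $N-m$ coordinate axes chosen at random, with explicit probabilities given by integrals over $3\times m$ matrices. That the result is a density contractor amounts to an inequality, \ref{ineq}, between the sections of the cross-polytope by $W$ and by a second subspace $V$. To prove it we replace the factors $e^{-|y_i|}$ in $\int_Ve^{-\|y\|_1}$, one at a time, by random Gaussian factors. The integrand on $W$ is modified at the same time, at a speed chosen to keep a certain ratio constant. Once all the factors on $V$ are Gaussian, the inequalities of Cauchy--Schwarz, Jensen and H\"older finish the argument.

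Several ingredients have a history. Gaussian mixtures were applied to sections of the cross-polytope by {\sc A. Eskenazis}, {\sc P. Nayar} and {\sc T. Tkocz} \cite{ENT,NAY.TKO}. The passage from $\R$ to $\R^3$ in \ref{identity} is an elementary instance of dimensional reduction in the sense of \cite{PAR.SOU,BRY.IMB}. Multiplying a density by exponential martingales is the principle of {\sc R. Eldan}'s stochastic localization \cite{ELD}, and a related use of Brownian hitting times occurs in \cite{SAB.ZEN}. What is new is the inequality \ref{ineq} and the coupling \ref{step}. The argument needs the norm to be a sum of absolute values of linear forms, or a limit of such sums. It does not decide the case $3\leq m\leq n-2$ for other norms.

\section{Preliminaries}

\begin{Empty}[Busemann--Hausdorff density]
\label{density}
We fix a Euclidean norm $|\cdot|$ on $X$. We write $\bG_m(X)$ for the Grassmannian of $m$ dimensional linear subspaces, and $\balpha(m)$ for the volume of the Euclidean unit ball of $\R^m$. Let $\nu$ be a norm on $X$ and $V\in\bG_m(X)$. By \cite{BUS.47}, the restriction of $\calH^m_\nu$ to $V$ is the Haar measure that gives mass $\balpha(m)$ to $V\cap\{\nu\leq1\}$. Hence $\calH^m_\nu=\psi_\nu(V)\calH^m_{|\cdot|}$ on $V$, where, in polar coordinates,
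\begin{equation}
\label{eq.polar}
\frac1{\psi_\nu(V)}=\int\nu^{-m}\,d\sigma_V\,.
\end{equation}
Here $\sigma_V$ is the uniform probability measure on the Euclidean unit sphere of $V$. We abbreviate $\psi=\psi_{\|\cdot\|}$. The \emph{Busemann--Hausdorff integrand} is defined on simple $m$ vectors by $\phi(\xi)=\psi(V)|\xi|$, where $V$ is the subspace associated with $\xi$, and $\phi(0)=0$.
\end{Empty}

\begin{Empty}[Hypermetric norms]
\label{hyper}
A seminorm $\nu$ on $X$ is \emph{hypermetric} if $\nu(x)=\|Ux\|_{L_1}$ for some linear map $U:X\to L_1[0,1]$. Sums of hypermetric seminorms are hypermetric. So are the norms of finite dimensional subspaces of $L_p$, $1\leq p\leq2$, because these embed isometrically in $L_1$ \cite{BDK}. In particular Euclidean seminorms are hypermetric.

\emph{Every hypermetric norm $\nu$ is the limit, uniformly on bounded sets, of norms $\nu_k$ such that $(X,\nu_k)$ is isometric to a subspace of some $\ell_1^{N_k}$.} Indeed, approximate by simple functions the images under $U$ of a basis of $X$. Finitely many simple functions lie in the span of the indicators of finitely many disjoint sets, and this span is isometric to some $\ell_1^N$.
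\end{Empty}

\begin{Empty}[$G$ chains]
\label{chains}
We use the conventions of \cite[Section 3]{DEP.VAS}. Thus $\calR_m(X,G)$ is the group of compactly supported rectifiable $G$ chains of dimension $m$, and $\calR_m^{\mathrm{loc}}(X,G)$ is the group of flat chains which are locally rectifiable. For a chain $B$ of dimension 0, the condition $\partial B=0$ means that its coefficients sum to zero. A \emph{White group} is a complete normed Abelian group in which every path of finite length is constant. Local compactness of $G$ enters only through the compactness theorem for flat chains, and we understand it in the sense required by that theorem: closed balls of $G$ are compact.
\end{Empty}

\begin{Empty}[Density contractors]
\label{def.dc}
Let $W\in\bG_m(X)$. Following \cite[Definition 5.3]{DEP.VAS}, a \emph{density contractor on $W$} is a Borel probability measure $\mu$ on the linear maps $\pi:X\to W$ such that
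\begin{equation*}
\int\calH^m_{\|\cdot\|}(\pi(A))\,d\mu(\pi)\leq\calH^m_{\|\cdot\|}(A)
\end{equation*}
for every Borel subset $A$ of every $V\in\bG_m(X)$, equality being required for $V=W$.

Let $\Pi(W)$ be the affine space of linear projectors of $X$ onto $W$, and let $J(\pi,V)$ be the Euclidean Jacobian of $\pi|_V$. If $\mu$ is carried by $\Pi(W)$ then the equality for $V=W$ is automatic. In that case $\mu$ is a density contractor if and only if
\begin{equation}
\label{eq.dc}
\int J(\pi,V)\,d\mu(\pi)\leq\frac{\psi(V)}{\psi(W)}\qquad\text{for every }V\in\bG_m(X)\,.
\end{equation}
\end{Empty}

\begin{Theorem}[De Pauw--Vasilyev, 2018]
\label{dpv}
Suppose that each member of $\bG_m(X)$ has a density contractor, and let $G$ be a complete normed Abelian group.
\begin{enumerate}
\item[(1)] $\calM_H$ is lower semicontinuous on $\calR_m(X,G)$ for the flat norm.
\item[(2)] If $\mu$ is a density contractor on some $W\in\bG_m(X)$, then $\int\calM_H(\pi_\#T)\,d\mu(\pi)\leq\calM_H(T)$ for all $T\in\calR_m(X,G)$.
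\item[(3)] If $G$ is a locally compact White group, then $(\calP)$ has a solution for each $B\in\calR_{m-1}(X,G)$ with $\partial B=0$.
\end{enumerate}
\end{Theorem}

Conclusion (1) combines Theorems 5.4 and 4.4 of \cite{DEP.VAS}. Conclusion (2) is contained in Theorem 5.12 there, and (3) follows from (1) and Theorem 3.6 there.

\begin{Empty}[Brownian motion]
\label{bm}
Let $\beta$ be a standard real Brownian motion. Besides It\^o's formula we need three classical facts, see \cite[Chapters II, IV and V]{REV.YOR} and \cite[Chapter IV]{IKE.WAT}.
\begin{enumerate}
\item[(1)] For $\ell>0$, the first time $\tau$ at which $\ell+\beta_t=0$ satisfies $0<\tau<\infty$ almost surely, and $\E\,e^{-\tau r^2/2}=e^{-\ell r}$ for all $r\geq0$.
\item[(2)] A stochastic differential equation with locally Lipschitz, possibly time dependent, coefficients on an open set has a unique maximal solution. If its lifetime $\zeta$ is finite, its path on $[0,\zeta)$ is not contained in a compact subset of that open set.
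\item[(3)] A continuous local martingale $M$ on a stochastic interval $[0,\zeta)$, with $M_0=0$, can be written $M_t=\beta'_{\la M\ra_t}$ for a Brownian motion $\beta'$, possibly on a larger probability space (Dambis, Dubins--Schwarz). Thus, almost surely, $M_t$ converges as $t\uparrow\zeta$ if $\la M\ra$ is bounded, and otherwise it takes every real value at times arbitrarily close to $\zeta$.
\end{enumerate}
\end{Empty}

\section{An inequality for sections of the cross-polytope}

\begin{Empty}[Notation]
\label{notation}
Let $\Lambda(N,m)$ be the set of subsets of $\{1,\ldots,N\}$ with $m$ elements. Sums over $\lambda$ run over $\Lambda(N,m)$ and, unless otherwise indicated, sums over $i$ run from 1 to $N$. Let $a$ be a real $N\times m$ matrix of rank $m$. We denote its rows by $a_1,\ldots,a_N\in\R^m$. The rows indexed by $\lambda$ form a square matrix $a^\lambda$, and we put $a_\lambda=\det a^\lambda$. Define
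\begin{equation*}
Z(a)=\int_{\R^m}\exp\Big(-\sum_i|\la a_i,x\ra|\Big)\,dx=m!\,\calL^m\{x:\|ax\|_1\leq1\}\,.
\end{equation*}
For $t\in(0,\infty)^N$ the Cauchy--Binet formula gives
\begin{equation*}
D_a(t):=\det\Big(\sum_it_i\,a_i\otimes a_i\Big)=\sum_\lambda a_\lambda^2\prod_{i\in\lambda}t_i>0\,.
\end{equation*}
With $\gamma=\int_{\R^m}e^{-|x|^2/2}dx$ we have
\begin{equation}
\label{eq.gauss}
\int_{\R^m}\exp\Big(-\frac12\sum_it_i\la a_i,x\ra^2\Big)\,dx=\gamma D_a(t)^{-1/2}\,.
\end{equation}
For a matrix $Y\in\R^{3\times m}$ let $r_i=r_i(Y)$ be the Euclidean length of $Ya_i\in\R^3$. If $a_\lambda\neq0$ we put
\begin{equation*}
Q_\lambda(a)=\gamma^{-2}\int_{\R^{3\times m}}\exp\Big(-\sum_ir_i\Big)\prod_{i\in\lambda}\frac1{r_i}\,dY\,,
\end{equation*}
and otherwise we put $Q_\lambda(a)=0$.
\end{Empty}

\begin{Proposition}
\label{identity}
$\sum_\lambda a_\lambda^2\,Q_\lambda(a)=Z(a)$.
\end{Proposition}

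\begin{proof}
Let $\tau=(\tau_1,\ldots,\tau_N)$ consist of independent copies of the hitting time of \ref{bm}(1) with $\ell=1$. Then $\E\,e^{-\tau_ir^2/2}=e^{-r}$, and differentiation gives $\E\,\tau_ie^{-\tau_ir^2/2}=e^{-r}/r$ for $r>0$. By Tonelli's theorem,
\begin{equation*}
\sum_\lambda a_\lambda^2\,Q_\lambda(a)=\gamma^{-2}\,\E\bigg[D_a(\tau)\int_{\R^{3\times m}}\exp\Big(-\frac12\sum_i\tau_ir_i^2\Big)\,dY\bigg]\,.
\end{equation*}
The integral factors over the three rows of $Y$, so it equals $\gamma^3D_a(\tau)^{-3/2}$ by \eqref{eq.gauss}. The right side is therefore $\E\,\gamma D_a(\tau)^{-1/2}$. By \eqref{eq.gauss} and Tonelli's theorem again, this is $Z(a)$.
\end{proof}

\begin{Theorem}
\label{ineq}
Any two real $N\times m$ matrices $a$ and $b$ of rank $m$ satisfy
\begin{equation*}
\sum_\lambda|a_\lambda b_\lambda|\,Q_\lambda(a)\leq\frac{Z(a)^2}{Z(b)}\,.
\end{equation*}
\end{Theorem}

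By \ref{identity}, equality holds when $b=a$. For the proof we place the three quantities involved in a family depending on $5N$ parameters.

\begin{Empty}[States]
\label{states}
Here and in the next two lemmas we assume that all the minors $a_\lambda$ and $b_\lambda$ are nonzero. In particular no row of $a$ or $b$ vanishes. We fix a compact set $C\subset\R^{3\times m}$ of positive measure on which $r_1,\ldots,r_N$ are positive.

A \emph{state} is a point $z=(u,v,w,\ell,s)$ with $u\in\R^N$ and $v,w,\ell,s\in[0,\infty)^N$, such that
\begin{equation}
\label{eq.state}
w_i^2\leq v_is_i\quad\text{and}\quad\ell_i+w_i>0\qquad\text{for }i=1,\ldots,N\,.
\end{equation}
It is important that the $u_i$ may be negative. With a state we associate
\begin{align*}
F(z)&=\int_{\R^m}\exp\Big(-\sum_i\big(u_i|\la a_i,x\ra|+\tfrac12v_i\la a_i,x\ra^2\big)\Big)\,dx\,,\\
K(z)&=\int_{\R^m}\exp\Big(-\sum_i\big(\ell_i|\la b_i,y\ra|+\tfrac12s_i\la b_i,y\ra^2\big)\Big)\,dy\,,\\
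H(z)&=\gamma^{-2}\int_C\exp\Big(-\sum_i\big(u_ir_i+\tfrac12v_ir_i^2\big)\Big)\sum_\lambda|a_\lambda b_\lambda|\prod_{i\in\lambda}\Big(w_i+\frac{\ell_i}{r_i}\Big)\,dY\,.
\end{align*}
By \eqref{eq.state} we have $\ell_i+s_i>0$ for every $i$, so the integrand of $K$ decays exponentially. Thus $H(z)$ and $K(z)$ are positive and finite, whereas $0<F(z)\leq\infty$. We shall prove that every state satisfies
\begin{equation}
\label{eq.goal}
H(z)K(z)\leq F(z)^2\,.
\end{equation}
\end{Empty}

\begin{Lemma}
\label{terminal}
Inequality \eqref{eq.goal} holds for every state with $\ell=0$.
\end{Lemma}

\begin{proof}
In this case all the $v_i$, $w_i$ and $s_i$ are positive. By \eqref{eq.state} and the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq.cs}
\sum_\lambda|a_\lambda b_\lambda|\prod_{i\in\lambda}w_i\leq D_a(v)^{1/2}D_b(s)^{1/2}\,.
\end{equation}
Put $p(x)=\sum_iu_i|\la a_i,x\ra|$ and $q(x)=\frac12\sum_iv_i\la a_i,x\ra^2$. Let $O$ be a random orthogonal $3\times3$ matrix with Haar distribution, and let $x_1,x_2,x_3\in\R^m$ be the rows of $OY$. The three numbers $\la a_i,x_k\ra$ are the coordinates of $OYa_i$, a uniform point of the sphere of radius $r_i$ in $\R^3$. Their squares add up to $r_i^2$, and each has mean absolute value $r_i/2$. Consequently
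\begin{equation*}
\sum_i\big(u_ir_i+\tfrac12v_ir_i^2\big)=\E\sum_{k=1}^3\big(\tfrac23p(x_k)+q(x_k)\big)\,.
\end{equation*}
We apply Jensen's inequality to the exponential, integrate in $Y$, and use that $Y\mapsto OY$ preserves Lebesgue measure. We then apply H\"older's inequality to $e^{-2p/3-q}=(e^{-p-q})^{2/3}(e^{-q})^{1/3}$. This gives
\begin{multline*}
\int_{\R^{3\times m}}\exp\Big(-\sum_i\big(u_ir_i+\tfrac12v_ir_i^2\big)\Big)\,dY\leq\bigg(\int_{\R^m}e^{-2p/3-q}\bigg)^3\\
\leq\bigg(\int_{\R^m}e^{-p-q}\bigg)^2\int_{\R^m}e^{-q}=F(z)^2\,\gamma D_a(v)^{-1/2}\,.
\end{multline*}
Together with \eqref{eq.cs} we obtain $H(z)\leq\gamma^{-1}D_b(s)^{1/2}F(z)^2$. Finally $K(z)=\gamma D_b(s)^{-1/2}$ by \eqref{eq.gauss}.
\end{proof}

\begin{Lemma}
\label{step}
Let $z$ be a state and $j$ an index with $\ell_j>0$. There is a random state $z'$, differing from $z$ only in the five coordinates of index $j$, such that
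\begin{enumerate}
\item[(1)] $\ell'_j=0$ and $H(z')/K(z')=H(z)/K(z)$ almost surely;
\item[(2)] $\E\,K(z')=K(z)$;
\item[(3)] $\E\,F(z')\leq F(z)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We freeze the coordinates of index other than $j$ and drop the index $j$. Thus $u,v,w,\ell,s$ are now real variables, $r=r_j$, and subscripts will denote time. The values corresponding to $z$ are $u_0,v_0,w_0,\ell_0,s_0$. Put $\theta=H(z)/K(z)$.

\emph{Differential identities.} We can write
\begin{equation}
\label{eq.H}
H=\int_Ce^{-ur-vr^2/2}\Big(f+\Big(w+\frac\ell r\Big)g\Big)\,dY\,,
\end{equation}
where $f\geq0$ and $g>0$ are continuous functions on $C$ that do not depend on the five variables. The positivity of $g$ comes from \eqref{eq.state} and from the assumption on the minors. Formula \eqref{eq.H} defines a smooth function of $(u,v,w,\ell)\in\R^4$, which satisfies
\begin{equation}
\label{eq.pdeH}
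\partial_vH+\tfrac12\partial_u^2H=0\,,\qquad\partial_wH+\partial_u\partial_\ell H=0\,,\qquad\partial_\ell^2H=0\,.
\end{equation}
The function $K$ depends only on $(\ell,s)\in[0,\infty)^2\setminus\{(0,0)\}$. Its integrand decays exponentially, locally uniformly on this set. Hence $K$ is smooth there, positive, and decreasing in each variable, and
\begin{equation}
\label{eq.pdeK}
\partial_sK+\tfrac12\partial_\ell^2K=0\,.
\end{equation}
When $\ell>0$, $s\geq0$ and $w\geq0$ we have $\partial_\ell H>0$, $\partial_uH<0$ and $\partial_\ell K<0$. In this region
\begin{equation*}
\kappa=\frac{\partial_\ell H-\theta\,\partial_\ell K}{-\partial_uH}
\end{equation*}
is therefore positive and locally Lipschitz. We extend $\kappa$ to $w<0$ by its value at $w=0$.

\emph{The diffusion.} Let $\ell_t=\ell_0+\beta_t$ and $s_t=s_0+t$, and let $\tau$ be the first zero of $\ell_t$. Consider the equations
\begin{equation*}
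du_t=\kappa_t\,d\beta_t\,,\qquad dv_t=\kappa_t^2\,dt\,,\qquad dw_t=\kappa_t\,dt\,,
\end{equation*}
where $\kappa_t=\kappa(u_t,v_t,w_t,\ell_t,s_t)$. By \ref{bm}(2) there is a maximal solution $(u_t,v_t,w_t,\ell_t)$ in $\R^3\times(0,\infty)$, with lifetime $\zeta\leq\tau$. The processes $v_t$ and $w_t$ are strictly increasing. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}
\label{eq.w}
w_t\leq\sqrt{v_0s_0}+\sqrt{(v_t-v_0)\,t}\leq\sqrt{v_ts_t}\,.
\end{equation}
Let $H_t$ and $K_t$ be the values of $H$ and $K$ along the solution. It\^o's formula reads
\begin{multline*}
dH_t=\big(\kappa_t\partial_uH+\partial_\ell H\big)\,d\beta_t\\
+\Big(\kappa_t^2\big(\partial_vH+\tfrac12\partial_u^2H\big)+\kappa_t\big(\partial_wH+\partial_u\partial_\ell H\big)+\tfrac12\partial_\ell^2H\Big)\,dt\,.
\end{multline*}
By \eqref{eq.pdeH} and the choice of $\kappa$, this reduces to $dH_t=\theta\,\partial_\ell K\,d\beta_t$. By \eqref{eq.pdeK} we also have $dK_t=\partial_\ell K\,d\beta_t$. Since $H_0=\theta K_0$, we conclude that
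\begin{equation}
\label{eq.ratio}
H_t=\theta K_t\qquad\text{for }0\leq t<\zeta\,.
\end{equation}

\emph{There is no explosion.} We argue on a fixed path, outside a null set. On $[0,\tau]$ the functions $\ell_t$ and $s_t$ are bounded, so $K_t$ is bounded away from zero. By \eqref{eq.ratio}, $H_t$ is bounded away from zero on $[0,\zeta)$.

Suppose that $v_t\to\infty$ as $t\uparrow\zeta$. The local martingale $u_t-u_0$ has quadratic variation $v_t-v_0$. Hence \ref{bm}(3) provides a sequence of times increasing to $\zeta$ at which $u_t=0$. Let $\varepsilon=\min_Cr>0$. At those times \eqref{eq.H} and \eqref{eq.w} give
\begin{equation*}
H_t\leq e^{-\varepsilon^2v_t/2}\Big(1+\sqrt{v_ts_t}+\frac{\ell_t}\varepsilon\Big)\int_C(f+g)\,dY\longrightarrow0\,,
\end{equation*}
a contradiction. Thus $v_t$ is bounded.

By \ref{bm}(3) and \eqref{eq.w}, it follows that $u_t$, $v_t$ and $w_t$ have finite limits as $t\uparrow\zeta$. In view of \ref{bm}(2) this forces $\zeta=\tau$. We let $z'$ be the point whose coordinates of index $j$ are the limits $(u_\tau,v_\tau,w_\tau,0,s_0+\tau)$. It is a state, because \eqref{eq.w} holds and $w_\tau>0$. Letting $t\uparrow\tau$ in \eqref{eq.ratio} proves (1).

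\emph{Expectations.} For each $\rho\geq0$, \ref{bm}(1) gives
\begin{equation*}
\E\,e^{-(s_0+\tau)\rho^2/2}=e^{-\ell_0\rho-s_0\rho^2/2}\,.
\end{equation*}
Moreover $e^{-u_t\rho-v_t\rho^2/2}$ is a positive local martingale on $[0,\tau)$. Fatou's lemma, applied along a localizing sequence of stopping times, gives
\begin{equation*}
\E\,e^{-u_\tau\rho-v_\tau\rho^2/2}\leq e^{-u_0\rho-v_0\rho^2/2}\,.
\end{equation*}
Take $\rho=|\la b_j,y\ra|$ in the first relation and $\rho=|\la a_j,x\ra|$ in the second. Multiplying by the frozen factors and integrating over $\R^m$, we obtain (2) and (3) from Tonelli's theorem.
\end{proof}

\begin{proof}[Proof of \ref{ineq}]
Assume first that all the minors $a_\lambda$ and $b_\lambda$ are nonzero. We prove \eqref{eq.goal} by induction on the number of indices $j$ with $\ell_j>0$. When there is none, \ref{terminal} applies. Otherwise choose such a $j$, let $z'$ be given by \ref{step}, and put $\theta=H(z)/K(z)$. The induction hypothesis and \ref{step}(1) give $F(z')\geq\sqrt\theta\,K(z')$ almost surely. Hence
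\begin{equation*}
F(z)\geq\E\,F(z')\geq\sqrt\theta\;\E\,K(z')=\sqrt\theta\,K(z)=\sqrt{H(z)K(z)}\,,
\end{equation*}
which completes the induction.

Now take the state with $u_i=\ell_i=1$ and $v_i=w_i=s_i=0$ for all $i$. Then $F(z)=Z(a)$ and $K(z)=Z(b)$. Let $C$ increase to the open set where all the $r_i$ are positive, whose complement is negligible. Then $H(z)$ increases to $\sum_\lambda|a_\lambda b_\lambda|Q_\lambda(a)$, and the inequality follows.

In general we approximate $a$ and $b$ by matrices $a^{(k)}$ and $b^{(k)}$ with nonzero maximal minors. The function $Z$ is continuous on matrices of rank $m$, and $Q_\lambda(a)\leq\liminf_kQ_\lambda(a^{(k)})$ by Fatou's lemma. The inequality therefore passes to the limit.
\end{proof}

\begin{Remark}
Two known theorems are contained in \ref{ineq}.
\begin{enumerate}
\item[(1)] Fix $\lambda$, let $b^\lambda$ be the identity, and let the other rows of $b$ vanish. We get $2^m|a_\lambda|Q_\lambda(a)\leq Z(a)^2$. Multiplying by $|a_\lambda|$, summing over $\lambda$ and using \ref{identity} yields $Z(a)\sum_\lambda|a_\lambda|\geq2^m$. This says that the zonotope $\sum_i[-a_i,a_i]$ has volume product at least $4^m/m!$, which is {\sc S. Reisner}'s inequality \cite{REI}.
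\item[(2)] Let $b_i=e^{t_i}a_i$ and $P_\lambda=a_\lambda^2Q_\lambda(a)/Z(a)$. We get
\begin{equation*}
\frac{Z(a)}{Z(b)}\geq\sum_\lambda P_\lambda\exp\Big(\sum_{i\in\lambda}t_i\Big)\geq\exp\Big(\sum_\lambda P_\lambda\sum_{i\in\lambda}t_i\Big)\,.
\end{equation*}
As $a$ is arbitrary, $t\mapsto\log Z(b)$ is concave. This is the theorem of Nayar and Tkocz \cite{NAY.TKO}. It corresponds to the geometric mean on the right, whereas a density contractor requires the arithmetic mean.
\end{enumerate}
\end{Remark}

\section{Density contractors}

\begin{Theorem}
\label{contractor}
Let $(X,\|\cdot\|)$ be a finite dimensional hypermetric normed space and $1\leq m\leq\dim X-1$. On every $W\in\bG_m(X)$ there is a density contractor carried by $\Pi(W)$.
\end{Theorem}

\begin{proof}[Proof of \ref{contractor} when $X$ is a subspace of $\ell_1^N$]
Choose an $N\times m$ matrix $a$ with range $W$. By \ref{density}, every Borel set $E\subset\R^m$ satisfies
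\begin{equation}
\label{eq.haus}
\calH^m_{\|\cdot\|}(a(E))=m!\,\balpha(m)\,\frac{\calL^m(E)}{Z(a)}\,.
\end{equation}
For $x\in X$ let $x^\lambda\in\R^m$ consist of the coordinates of $x$ indexed by $\lambda$. When $a_\lambda\neq0$, the formula $\pi_\lambda(x)=a(a^\lambda)^{-1}x^\lambda$ defines a projector of $X$ onto $W$. We put
\begin{equation*}
\mu=\sum_{\lambda\,:\,a_\lambda\neq0}\frac{a_\lambda^2\,Q_\lambda(a)}{Z(a)}\,\boldsymbol{\delta}_{\pi_\lambda}\,.
\end{equation*}
This is a probability measure by \ref{identity}.

Let $V\in\bG_m(X)$ be the range of an $N\times m$ matrix $b$, and let $A=b(E)$ be a Borel subset of $V$. Then $\pi_\lambda(A)$ is the image under $a$ of the set $(a^\lambda)^{-1}b^\lambda(E)$, whose Lebesgue measure is $|b_\lambda/a_\lambda|\,\calL^m(E)$. We use \eqref{eq.haus}, then \ref{ineq}, then \eqref{eq.haus} for $b$:
\begin{equation*}
\begin{split}
\int\calH^m_{\|\cdot\|}(\pi(A))\,d\mu(\pi)&=m!\,\balpha(m)\,\frac{\calL^m(E)}{Z(a)^2}\sum_\lambda|a_\lambda b_\lambda|\,Q_\lambda(a)\\
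&\leq m!\,\balpha(m)\,\frac{\calL^m(E)}{Z(b)}=\calH^m_{\|\cdot\|}(A)\,.
\end{split}
\end{equation*}
Thus $\mu$ is a density contractor.
\end{proof}

\begin{proof}[Proof of \ref{contractor} for an arbitrary hypermetric norm]
Let $\nu_k\to\|\cdot\|$ be as in \ref{hyper}. The first case provides probability measures $\mu_k$ on $\Pi(W)$ such that, for every $V\in\bG_m(X)$,
\begin{equation}
\label{eq.muk}
\int J(\pi,V)\,d\mu_k(\pi)\leq\frac{\psi_{\nu_k}(V)}{\psi_{\nu_k}(W)}\,.
\end{equation}
By \eqref{eq.polar} the right side tends to $\psi(V)/\psi(W)$.

Choose an orthonormal basis $e_1,\ldots,e_n$ of $X$ whose first $m$ vectors span $W$. The numbers $\la\pi(e_j),e_i\ra$, $i\leq m<j$, are affine coordinates on $\Pi(W)$. Let $V_{i,j}$ be spanned by $e_1,\ldots,e_m$ with $e_i$ replaced by $e_j$. Then $J(\pi,V_{i,j})=|\la\pi(e_j),e_i\ra|$. Thus \eqref{eq.muk} bounds the first moments of the $\mu_k$ uniformly in $k$.

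By Prokhorov's theorem a subsequence converges weakly to a probability measure $\mu$ on $\Pi(W)$. For each $V$ the function $J(\cdot,V)$ is continuous and nonnegative, so its integral is lower semicontinuous under weak convergence. Hence $\mu$ satisfies \eqref{eq.dc}.
\end{proof}

\begin{Remark}
One cannot ask for a Dirac mass in \ref{contractor}. Indeed $\ell_1^4$ contains a 2 dimensional subspace onto which no projector contracts $\calH^2_{\|\cdot\|}$, see \cite[Theorem 1]{VAS}.
\end{Remark}

\begin{Theorem}
\label{convex}
Let $X$ and $m$ be as in \ref{contractor}. For every simple $\xi_0\in\bigwedge_mX$ there is a linear form $\omega$ on $\bigwedge_mX$ such that $\omega(\xi_0)=\phi(\xi_0)$ and $|\omega(\xi)|\leq\phi(\xi)$ for all simple $\xi$. In particular $\phi$ is the restriction of a norm on $\bigwedge_mX$.
\end{Theorem}

\begin{proof}
We may assume that $|\xi_0|=1$. Let $W$ be the subspace associated with $\xi_0$ and let $\mu$ be given by \ref{contractor}. If $\xi$ is a simple unit $m$ vector associated with $V$, then $|\la(\bigwedge_m\pi)\xi,\xi_0\ra|=J(\pi,V)$. Simple $m$ vectors span $\bigwedge_mX$, so by \eqref{eq.dc} the formula
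\begin{equation*}
\omega(\xi)=\psi(W)\int\big\la({\textstyle\bigwedge_m}\pi)\xi,\xi_0\big\ra\,d\mu(\pi)
\end{equation*}
defines a linear form with both properties.

For $\eta\in\bigwedge_mX$ let $\Phi(\eta)$ be the infimum of $\sum_k\phi(\xi_k)$ over all finite decompositions $\eta=\sum_k\xi_k$ into simple $m$ vectors. Since $\psi$ is bounded away from zero, $\Phi$ is a norm. Applying $\omega$ to any decomposition of $\xi_0$ gives $\Phi(\xi_0)\geq\phi(\xi_0)$, and the reverse inequality is trivial.
\end{proof}

\section{Mass minimizing chains of arbitrary dimension and codimension}

\begin{Theorem}
\label{lsc}
Let $(X,\|\cdot\|)$ be a finite dimensional hypermetric normed space, $1\leq m\leq\dim X-1$, and let $G$ be any complete normed Abelian group.
\begin{enumerate}
\item[(1)] $\calM_H$ is lower semicontinuous on $\calR_m(X,G)$ for the flat norm.
\item[(2)] If $S,T\in\calR_m(X,G)$ have the same boundary and $S$ is supported in an affine $m$ plane, then $\calM_H(S)\leq\calM_H(T)$.
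\end{enumerate}
\end{Theorem}

\begin{proof}
Conclusion (1) follows from \ref{contractor} and \ref{dpv}(1). For (2) we translate so that $S$ is supported in some $W\in\bG_m(X)$, and we take $\mu$ from \ref{contractor}. For $\pi\in\Pi(W)$, the chain $\pi_\#T-S=\pi_\#(T-S)$ is a compactly supported $m$ dimensional cycle in $W$. It vanishes by the constancy theorem \cite[Theorem 6.4]{DEP.HAR}. Hence \ref{dpv}(2) gives $\calM_H(S)=\int\calM_H(\pi_\#T)\,d\mu(\pi)\leq\calM_H(T)$.
\end{proof}

We can now state the extension of \cite[Theorem 8.1]{DEP.VAS}.

\begin{Theorem}
\label{main}
Suppose that
\begin{enumerate}
\item[(A)] $X$ is a normed space of finite dimension $n$, and $1\leq m\leq n-1$;
\item[(B)] $X$ is isometric to a subspace of $L_1$, or $m\in\{2,n-1\}$;
\item[(C)] $G$ is a locally compact White group, as in \ref{chains}.
\end{enumerate}
Then every cycle $B\in\calR_{m-1}(X,G)$ bounds a chain $T\in\calR_m^{\mathrm{loc}}(X,G)$ whose Hausdorff mass is least among all members of $\calR_m^{\mathrm{loc}}(X,G)$ with boundary $B$. In particular this holds for all $1\leq m<n$ in $\ell_p^n$, $1\leq p\leq2$.
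\end{Theorem}

\begin{proof}
The cases $m\in\{2,n-1\}$ are those of De Pauw and Vasilyev. When $X$ is isometric to a subspace of $L_1$, the hypothesis of \ref{dpv} holds by \ref{contractor}, and \ref{dpv}(3) is the assertion.
\end{proof}

\section{Ellipticity}

In this section $G=\bZ$ and $\calM$ denotes the Euclidean mass. The following quantitative form of \ref{lsc}(2) is Almgren's ellipticity condition \cite[5.1.2]{GMT}, on which the regularity theory for smooth integrands in \cite[5.3]{GMT} is based. The Euclidean norm in the statement is arbitrary, so the norms concerned are dense among hypermetric norms.

\begin{Theorem}
\label{elliptic}
Suppose that $\|\cdot\|=\nu_0+|\cdot|$ for a hypermetric norm $\nu_0$ on $X$, and let $1\leq m\leq\dim X-1$. There is $c>0$ such that
\begin{equation*}
\calM_H(T)-\calM_H(S)\geq c\,\big(\calM(T)-\calM(S)\big)
\end{equation*}
whenever $S,T\in\calR_m(X,\bZ)$ have the same boundary and $S$ is supported in an $m$ plane, with constant orientation.
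\end{Theorem}

\begin{proof}
The positive constants below depend only on $\nu_0$, $|\cdot|$ and $m$. Let $\xi_0$ be the unit $m$ vector orienting $S$, let $W$ be the associated subspace, and let $\pi_W$ be the orthogonal projector onto $W$. The norm
\begin{equation*}
\nu(x)=\nu_0(x)+|\pi_W(x)|
\end{equation*}
is hypermetric, lies between $\nu_0$ and $\|\cdot\|$, and agrees with $\|\cdot\|$ on $W$. For $|x|=1$ it satisfies $\|x\|-\nu(x)\geq\frac12\dist(x,W)^2$, the distance being Euclidean.

Let $\xi$ be a simple unit $m$ vector associated with $V$, and let $\vartheta_1,\ldots,\vartheta_m$ be the principal angles between $V$ and $W$. By \eqref{eq.polar},
\begin{equation*}
\psi(V)-\psi_\nu(V)\geq c_1m\int\dist(x,W)^2\,d\sigma_V(x)=c_1\sum_{k=1}^m\sin^2\vartheta_k\geq c_1\big(1-\la\xi,\xi_0\ra^2\big)\,.
\end{equation*}
We apply \ref{convex} to $\nu$ and $\xi_0$. The resulting form $\omega$ satisfies $\omega(\xi_0)=\psi(W)$ and
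\begin{equation}
\label{eq.gap}
\phi(\xi)-\omega(\xi)\geq c_1\big(1+\la\xi,\xi_0\ra\big)\big(1-\la\xi,\xi_0\ra\big)\,.
\end{equation}
The norm of $\omega$ is bounded independently of $W$, and $\omega(-\xi_0)\leq-\min\psi$. Hence there is $\delta>0$ such that $\omega(\xi)\leq0$ whenever $|\xi+\xi_0|\leq\delta$. For those $\xi$ we have $\phi(\xi)-\omega(\xi)\geq\min\psi$. For the other $\xi$ we have $1+\la\xi,\xi_0\ra\geq\delta^2/2$, and we use \eqref{eq.gap}. In both cases
\begin{equation*}
\phi(\xi)-\omega(\xi)\geq c\,\big(1-\la\xi,\xi_0\ra\big)\,.
\end{equation*}
We integrate this inequality over $T$. Constant forms are exact, so they take the same value on $T$ as on $S$. The value of $\omega$ on $S$ is $\calM_H(S)$, and that of $\la\cdot,\xi_0\ra$ is $\calM(S)$. This gives the conclusion.
\end{proof}

\begin{Example}
The Euclidean summand cannot be dropped from \ref{elliptic}. Let $m\geq2$ and $X=\ell_1^{m+1}$. Let $\Delta\subset\R^2$ be the triangle with vertices $0$, $e_1$ and $e_1+e_2$. Write the boundary of the oriented prism $\Delta\times[0,R]^{m-1}$ as $S-T$, where $S$ is the facet over the hypotenuse. By \eqref{eq.haus}, the Hausdorff measure of $S$ is the sum of those of the two facets over the legs. The remaining facets have measure $O(R^{m-2})$. Thus $\calM_H(T)-\calM_H(S)=O(R^{m-2})$ as $R\to\infty$, whereas $\calM(T)-\calM(S)\geq(2-\sqrt2)R^{m-1}$.
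\end{Example}

\end{document}
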